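# Two clocks and two parameters: the decidability frontier for parametric timed automata

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1993 Alur, Henzinger and Vardi showed that reachability for parametric timed automata is decidable with one parametric clock and undecidable with three. They left the case of two clocks open. We prove that it is undecidable, already with two parameters, no further clocks, and only equality guards. The parameters may be integer, rational or real. We also show that emptiness is undecidable for the "simple programs" of Ibarra, Jiang, Tran and Wang, already with two inputs. Conversely, we prove that reachability with two clocks and one parameter is decidable in dense time. This determines exactly which numbers of clocks and parameters give a decidable problem.

## 1. Introduction

The reachability relation of a timed automaton is definable in linear arithmetic [9]. Motivated by parametric verification, Clemente and Lasota extended this to timed pushdown automata [8]. These results handle unknown initial and final clock values. The basic question of parametric verification concerns unknown constants in the *guards*.

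A **parametric timed automaton** (PTA) has finitely many locations, clocks, parameters and edges, with an initial and a target location. Each edge has a guard and a set of clocks to reset. A guard is a conjunction of comparisons $x\bowtie e$, where $x$ is a clock, $e$ is a parameter or a natural number, and ${\bowtie}\in\{<,\le,=,\ge,>\}$. All clocks start at $0$. A step is a nonnegative delay followed by an enabled edge. Delays are real in *dense time* and integral in *discrete time*.

A valuation of the parameters is **good** if the target is reachable under it. **Parametric reachability** over $\mathbb N$, $\mathbb Q_{\ge0}$ or $\mathbb R_{\ge0}$ asks whether there is a good valuation in that domain. A clock is *parametric* if it is compared with a parameter.

### Previous results

- With one clock the problem is decidable. Over $\mathbb N$ it remains decidable with one parametric clock and any number of other clocks [1, 4, 7, 18].
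- With three clocks it is undecidable [1], even with one integer parameter (Beneš, Bezděk, Larsen and Srba [4]).
- With rational parameters it is undecidable for one parametric and three other clocks (Miller [18]).
- With two parametric clocks and **one** integer parameter, in discrete time, it is decidable (Bundala and Ouaknine [7]) and EXPSPACE-complete (Göller and Hilaire [11]).
- With two clocks and one real parameter, decidability was known when no edge tests and resets the same clock (Bersani, Rossi and San Pietro [5]).

The general two-clock case has been open since [1]; see [2, 7, 11]. As observed in [1], it subsumes existential Presburger arithmetic with divisibility, which is decidable [3, 16]. It also subsumes the open emptiness problem for the *simple programs* of Ibarra et al. [14], defined in Section 2. That problem is decidable for one input [7].

### New results

**Theorem A.** *Parametric reachability is undecidable, and $\Sigma^0_1$-complete, for PTAs with two clocks $x,y$ and two parameters $p,q$. This holds over $\mathbb N$, $\mathbb Q_{\ge0}$ and $\mathbb R_{\ge0}$ in dense time, and over $\mathbb N$ in discrete time. It holds even if every edge is of one of four kinds:*

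| kind | $\mathsf S$ | $\mathsf L$ | $\mathsf T$ | $\mathsf Z$ |
|---|---|---|---|---|
| guard | $x=1$ | $x=p$ | $y=q$ | $y=0$ |
| reset | $x$ | $x$ | $y$ | $y$ |

**Theorem B.** *Every recursively enumerable subset of $\mathbb N^d$ is, effectively, a projection of the set of inputs accepted by a deterministic simple program. Emptiness is undecidable for deterministic simple programs with two inputs.*

**Theorem C.** *For PTAs with two clocks and one parameter, parametric reachability in dense time is decidable over $\mathbb N$, $\mathbb Q_{\ge0}$ and $\mathbb R_{\ge0}$. Moreover, the good positive rational values, encoded by their runs of Euclid's algorithm, form an effectively regular language.*

**Corollary D.** *In each setting of Theorem A, parametric reachability with $c\ge1$ clocks and $k\ge1$ parameters is decidable if and only if $c=1$ or $(c,k)=(2,1)$.*

### Method and credits

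A simple program can test divisibility. To get multiplication, it suffices to certify that one number is at most polynomially larger than another, while still allowing their ratio to be unbounded. This idea goes back to Kosovskii [15].

We obtain the certificate by iterating a piecewise translation with three pieces, from a family studied by Boshernitzan and Kornfeld and by Bruin and Troubetzkoy [6]. The family is self-similar, so an orbit implicitly runs a multidimensional continued fraction algorithm on the three lengths. We force this algorithm onto one periodic path by repeating the test on images of the input under commuting matrices. The same device appears in Gambhir's recent undecidability proof for word equations with length constraints [10], where the tests are systems of word equations. We use no result of that paper.

Section 4 packs all the inputs into two parameters by Gödel's Chinese remainder coding, and stores the register as a clock difference, as in [1, 12]. Section 5 combines a variant of the corner-point abstraction [19] with an automatic presentation of rational rotations, in the spirit of [13].

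Apart from textbook facts, the proofs of Theorems A–C rely only on the Davis–Putnam–Robinson–Matiyasevich (DPRM) theorem [17]: every recursively enumerable subset of $\mathbb N^d$ is, effectively, a projection of the set of natural solutions of a polynomial equation with integer coefficients.

## 2. Simple programs and an interval map

A **simple program** has read-only inputs $u_1,\dots,u_k\in\mathbb N$ and one integer register $z$, initially $0$. Its instructions are

$$z:=z\pm1,\qquad z:=z\pm u_i,\qquad \textbf{if } z\ge0 \textbf{ goto } \ell \textbf{ else goto } \ell',\qquad \textbf{accept}.$$

It is deterministic, and it rejects by looping forever. Call a relation on $\mathbb N$ **checkable** if it is the set of inputs accepted by a simple program. Call it **definable** if it is a projection of a checkable relation.

A program can add to $z$ any fixed integer affine form in its inputs. It can compare $z$ with such a form, by subtracting, testing and adding back. It can reset $z$ to $0$ by unit steps. Hence checkable relations include linear inequalities, and are closed under conjunction and affine substitution. Divisibility by a positive number is checkable by repeated subtraction.

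For a triple $\mathbf u=(a,b,c)$ of positive integers, define a map $f_{\mathbf u}$ from the integer interval $[0,a+b+c)$ to itself:

$$
f_{\mathbf u}(z)=\begin{cases}
z+b+c & z\in I_1=[0,a),\\
z-a & z\in I_2=[a,a+b),\\
z-a-b & z\in I_3=[a+b,a+b+c).
\end{cases}
$$

For $j=2,3$ put

$$\rho_j(\mathbf u)=\min\{f_{\mathbf u}(z): z\in I_j \text{ lies on the forward orbit of } 0\},$$

with $\min\emptyset=\infty$. This measures how close the orbit comes to the left end of $I_j$. Write $\rho=\rho_3$.

**The relation $\rho(\mathbf u)\le g$ is checkable.** Iterate $f_{\mathbf u}$ from $0$, and accept when the third branch produces a value at most $g$.

We use the symmetric matrix

$$M=\begin{pmatrix}1&1&0\\1&1&1\\0&1&0\end{pmatrix},\qquad M(a,b,c)=(a+b,\ a+b+c,\ b).$$

Its determinant is $-1$, so $M^{-1}$ is integral. Its characteristic polynomial $\lambda^3-2\lambda^2-\lambda+1$ is irreducible over $\mathbb Q$. The eigenvectors $\mathbf v_i=(\lambda_i^2-\lambda_i-1,\ \lambda_i,\ 1)$ are orthogonal. To three decimals:

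| $i$ | $\lambda_i$ | $\mathbf v_i$ | $\langle\mathbf v_i,\mathbf v_i\rangle$ |
|---|---|---|---|
| 0 | $2.247$ | $(1.802,\ 2.247,\ 1)$ | $9.296$ |
| 1 | $0.555$ | $(-1.247,\ 0.555,\ 1)$ | $2.863$ |
| 2 | $-0.802$ | $(0.445,\ -0.802,\ 1)$ | $1.841$ |

In particular,

$$7<(\lambda_0/\lambda_i)^2<17\quad(i=1,2),\qquad \lambda_0\lambda_1^2<1. \tag{1}$$

Call a vector *positive* if all its entries are positive. Define an open cone of positive vectors and a linear form by

$$H=\{(a,b,c)\in\mathbb R^3: 0<a<c<a+b\},\qquad \gamma(a,b,c)=c-a.$$

**Lemma 1.** *Let $\mathbf u=(a,b,c)$ range over positive integer triples.*

1. *If $\rho(\mathbf u)<\infty$, then $\rho(M^2\mathbf u)=\rho(\mathbf u)$.*
2. *If $\mathbf u\in H$, then $\rho(\mathbf u)=\gamma(\mathbf u)$.*
3. *There is an open cone $V$ of positive vectors, containing $\mathbf v_0$, such that $\rho(\mathbf u)<c$ whenever $\mathbf u\in V$.*

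*Proof.* We describe two maps whose first-return map to $[0,a+b+c)$ is $f_{\mathbf u}$. Below, $I_1,I_2,I_3$ are the intervals of $f_{\mathbf u}$.

First let $\mathbf u'=(a,b,a+b+c)$. On $I_2$ and $I_3$, the map $f_{\mathbf u'}$ agrees with $f_{\mathbf u}$ and uses the same branches. A point $z\in I_1$ moves by

$$z\mapsto z+a+2b+c\mapsto z+b+c=f_{\mathbf u}(z),$$

where the second step uses the third branch. These extra uses of the third branch produce values greater than $c$. The third branch of $f_{\mathbf u}$ produces values less than $c$. Therefore

$$\rho_2(\mathbf u')=\rho_2(\mathbf u),\qquad \rho_3(\mathbf u')=\rho_3(\mathbf u)\ \text{ if }\rho_3(\mathbf u)<\infty .$$

Next let $\mathbf u''=(a+b,c,b)$. On $I_1$, the map $f_{\mathbf u''}$ agrees with $f_{\mathbf u}$ and uses its first branch. On $I_3$ it agrees with $f_{\mathbf u}$ and uses its second branch. A point $z\in I_2$ moves by

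$$z\mapsto z+b+c\mapsto z-a=f_{\mathbf u}(z),$$

using the first branch and then the third. Therefore

$$\rho_2(\mathbf u'')=\rho_3(\mathbf u),\qquad \rho_3(\mathbf u'')=\rho_2(\mathbf u).$$

Since $M\mathbf u=(\mathbf u')''$, we obtain

$$\rho_3(M\mathbf u)=\rho_2(\mathbf u),\qquad \rho_2(M\mathbf u)=\rho_3(\mathbf u)\ \text{ if }\rho_3(\mathbf u)<\infty. \tag{2}$$

Part 1 follows.

For part 2, let $a<c<a+b$. The set $[0,c)\cup[b+c,a+b+c)$ contains $0$ and is invariant, because

$$[0,a)\to[b+c,a+b+c)\to[c-a,c),\qquad [a,c)\to[0,c-a).$$

Its intersection with $I_3$ is $[b+c,a+b+c)$, so $\rho(\mathbf u)\ge c-a$. The orbit begins $0\mapsto b+c\mapsto c-a$, which gives equality.

For part 3, let $W$ be the open cone of positive triples with $c<a<b+c$. For integer $\mathbf u\in W$ we have $f_{\mathbf u}(0)\in I_2$, so $\rho_2(\mathbf u)<\infty$. Put $V=MW$. Since $\mathbf v_0\in W$, also $\mathbf v_0\in V$. By (2), $\rho$ is finite at integer points of $V$, and a finite value of $\rho(a,b,c)$ is less than $c$. ∎

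## 3. Defining multiplication

Write a vector as $\mathbf w=\sum_i\xi_i(\mathbf w)\mathbf v_i$, where $\xi_i(\mathbf w)=\langle\mathbf w,\mathbf v_i\rangle/\langle\mathbf v_i,\mathbf v_i\rangle$.

Repeated application of $M^{-2}$ drives the direction of a positive integer vector away from $\mathbf v_0$. On the way, the direction must pass through the compact set

$$K=\{\mathbf v_0+s\mathbf v_1+t\mathbf v_2:\ 1\le\max(|s|,|t|)\le17\}.$$

The next lemma lets $\rho$ measure the size of the vector at that moment.

**Lemma 2.** *There is a finite set $\mathcal F$ of integer matrices with two properties.*

- *Each $A\in\mathcal F$ commutes with $M$ and maps $\mathbf v_0$ to a positive multiple of itself.*
- *For every $\mathbf w\in K$, some $A\in\mathcal F$ satisfies $A\mathbf w\in H$ and $\gamma(A\mathbf w)>1$.*

*Proof.* The cone $H$ contains both

$$\mathbf v_0+\mathbf v_1\approx(0.555,\,2.802,\,2)\quad\text{and}\quad \mathbf v_0+2\mathbf v_2\approx(2.692,\,0.643,\,3).$$

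Let $\mathbf w=\mathbf v_0+s\mathbf v_1+t\mathbf v_2\in K$. Choose a real polynomial $P$ of degree at most two whose values at $(\lambda_0,\lambda_1,\lambda_2)$ are $(1,1/s,0)$ if $s\ne0$, and $(1,0,2/t)$ otherwise. Then $P(\lambda_0)>0$ and $P(M)\mathbf w\in H$.

These two conditions on $P$ are open and invariant under positive scaling. So we may assume that $P$ has integer coefficients and that $\gamma(P(M)\mathbf w)>1$. The matrix $P(M)$ then works on a neighbourhood of $\mathbf w$. Finitely many such neighbourhoods cover $K$. ∎

Fix $\mathcal F$ once and for all. It does not depend on any problem instance, so the reductions below are computable. Define the checkable relation

$$\mathrm{Test}(\mathbf u,g):\quad \mathbf u\text{ is positive, and for all }A\in\mathcal F,\ A\mathbf u\text{ is positive and }\rho(A\mathbf u)\le g.$$

**Lemma 3.** *If $\mathrm{Test}(\mathbf u,g)$ holds, then $\xi_0(\mathbf u)\,\xi_1(\mathbf u)^2\le289\,g^3$.*

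*Proof.* For vectors with $\xi_0>0$, put $\delta=\max(|\xi_1|,|\xi_2|)/\xi_0$.

Each entry of $\mathbf v_1$ and $\mathbf v_2$ is at most the corresponding entry of $\mathbf v_0$ in absolute value. Since $\mathbf u$ is positive, $|\langle\mathbf u,\mathbf v_i\rangle|\le\langle\mathbf u,\mathbf v_0\rangle$, and so $\delta(\mathbf u)\le10$. Also $\delta(\mathbf u)>0$, because $\mathbf v_0$ is not proportional to an integer vector.

By (1), each application of $M^{-2}$ multiplies $\delta$ by a factor between $7$ and $17$. Take the least $n\ge0$ such that the integer vector $\mathbf w=M^{-2n}\mathbf u$ has $\delta(\mathbf w)\ge1$. Then $\mathbf w/\xi\in K$, where $\xi=\xi_0(\mathbf w)>0$.

Lemma 2 gives $A\in\mathcal F$ with $A\mathbf w\in H$ and $\gamma(A\mathbf w)>\xi$. Since $A\mathbf u=M^{2n}A\mathbf w$, parts 1 and 2 of Lemma 1 give

$$g\ge\rho(A\mathbf u)=\rho(A\mathbf w)=\gamma(A\mathbf w)>\xi .$$

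Finally, $\xi_0(\mathbf u)=\lambda_0^{2n}\xi$ and $|\xi_1(\mathbf u)|\le17\lambda_1^{2n}\xi$. By (1),

$$\xi_0(\mathbf u)\,\xi_1(\mathbf u)^2\le289\,(\lambda_0\lambda_1^2)^{2n}\xi^3\le289\,g^3. \qquad ∎$$

The coordinate $\xi_1(\mathbf u)$ can be tiny. However, it cannot be tiny for both $\mathbf u$ and a fixed translate of $\mathbf u$. Put $\mathbf e=(0,0,600)$ and consider the definable relation

$$\mathrm{Growth}(g,X):\quad \exists\,\mathbf u=(a,b,c)\ \big[\mathrm{Test}(\mathbf u,g)\wedge \mathrm{Test}(\mathbf u+\mathbf e,g)\wedge X\le c\big].$$

**Lemma 4.**

1. *$\mathrm{Growth}(g,X)$ implies $X\le g^3/2$.*
2. *For every $B$ there is $g\ge B$ such that $\mathrm{Growth}(g,X)$ holds for all $X\le Bg$.*

*Proof.* For part 1, note that $\xi_1(\mathbf e)>200$. Hence some $\tilde{\mathbf u}\in\{\mathbf u,\mathbf u+\mathbf e\}$ has $|\xi_1(\tilde{\mathbf u})|>100$. By Lemma 3,

$$X\le c\le\langle\tilde{\mathbf u},\mathbf v_0\rangle\le10\,\xi_0(\tilde{\mathbf u})\le\frac{2890}{10^4}\,g^3\le g^3/2.$$

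For part 2, let $U$ be the set of positive vectors $\mathbf w$ such that $A\mathbf w\in V$ for all $A\in\mathcal F$. This is an open cone containing $\mathbf v_0$, so it contains an integer vector $\mathbf w$. Let $C$ be an integer strictly larger than the third entry of every $A\mathbf w$, $A\in\mathcal F$.

The third entry of $M^{2n}\mathbf w$ tends to infinity with $n$. Fix $n$ for which it is at least $BC$. For every sufficiently large integer $t$, the integer vectors

$$\mathbf w_1=t\mathbf w,\qquad \mathbf w_2=t\mathbf w+M^{-2n}\mathbf e$$

lie in $U$, and every $A\mathbf w_i$ has third entry at most $Ct$. Fix such a $t\ge B$, and put $g=Ct$ and $\mathbf u=M^{2n}\mathbf w_1$. Then $\mathbf u+\mathbf e=M^{2n}\mathbf w_2$.

The matrix $M$ preserves positivity. By parts 3 and 1 of Lemma 1,

$$\rho(AM^{2n}\mathbf w_i)=\rho(M^{2n}A\mathbf w_i)=\rho(A\mathbf w_i)\le g .$$

So both tests hold. The third entry of $\mathbf u$ is at least $tBC=Bg$. ∎

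**Lemma 5.** *For $r,s,t\in\mathbb N$, we have $t=rs$ if and only if there are $g,X\in\mathbb N$ with*

$$g\ge\max(2,r,s,t),\qquad \mathrm{Growth}(g,X),$$
$$g+i\mid X+ir\quad(i=0,1,2),\qquad g+s+i\mid X+ir+t\quad(i=0,1).$$

*Hence multiplication is definable.*

*Proof.* Suppose $t=rs$. Take $g$ from Lemma 4(2) with $B=\max(2,r,s,t)$, and put $X=rg$. Then $X+ir=r(g+i)$ and $X+ir+t=r(g+s+i)$.

Conversely, suppose the conditions hold. Then $X-rg$ is divisible by

$$\operatorname{lcm}(g,g+1,g+2)\ge g(g+1)(g+2)/2>g^3/2.$$

Both $X$ and $rg$ lie in $[0,g^3/2]$, so $X=rg$. The last two divisibilities now say that $t-rs$ is divisible by the coprime numbers $g+s$ and $g+s+1$. Their product exceeds $g^2$, while $t$ and $rs$ lie in $[0,g^2]$. Thus $t=rs$. ∎

By introducing variables for subterms, any polynomial equation over $\mathbb N$ becomes a conjunction of linear equations and equations $t=rs$. Lemma 5 and DPRM therefore prove **the first assertion of Theorem B**. In particular, nonemptiness of simple programs is $\Sigma^0_1$-hard.

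## 4. Two parameters and two clocks

Fix a simple program $\mathcal P$ with inputs $u_1,\dots,u_k$. Put $n=2k+4$ and $N=n!$. For an integer $p\ge1$, let

$$m_i=1+iNp\qquad(1\le i\le n).$$

These numbers are odd and greater than $4p$. They are also pairwise coprime: a prime dividing $m_i$ and $m_j$, with $i\ne j$, would divide $(i-j)Np$, hence $Np$, hence $1$.

### 4.1 Simple programs with two inputs

We build a program with inputs $p,q$. It checks that $p\ge1$, and that each residue $u_i:=q\bmod m_i$, for $1\le i\le k$, is at most $p$. It then resets $z$ and simulates $\mathcal P$, rejecting if a simulated instruction ever leaves $|z|>p$.

To simulate $z:=z\pm u_i$, it adds $\pm q$ and then repeatedly adds or subtracts $m_i$ until $z\in[-2p,\,m_i-2p)$. The intended result lies in $[-2p,2p]$, so this computes it exactly.

Thus acceptance implies that $\mathcal P$ accepts some input. Conversely, given an accepting run of $\mathcal P$, choose $p$ larger than its inputs and all its values of $|z|$. Then choose $q$ by the Chinese remainder theorem. **This completes the proof of Theorem B.** ∎

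### 4.2 Proof of Theorem A

A PTA with edges of the four permitted kinds is a nondeterministic finite automaton over $\{\mathsf S,\mathsf L,\mathsf T,\mathsf Z\}$. We may therefore specify it by a regular language.

Write $c\xrightarrow{w}c'$ if the word $w$ can be executed from $(x,y)=(0,c)$ and ends in $(x,y)=(0,c')$. For a language, the notation means that this holds for some word in it. For now, $p$ and $q$ are arbitrary nonnegative reals.

The letter $\mathsf S$ adds its duration $1$ to $c$, and $\mathsf L$ adds its duration $p$. The letter $\mathsf Z$ tests $c=0$.

Let $w\in\{\mathsf S,\mathsf L\}^*$ have total duration $\tau$, and let $\mathsf X\in\{\mathsf S,\mathsf L\}$ have duration $d$. Then

$$c\xrightarrow{w\,\mathsf T\,\mathsf X}c'\iff c'=c+\tau+d-q\ \text{ and }\ 0\le c'\le d. \tag{3}$$

Indeed, the delay before $\mathsf T$ must be $q-c-\tau$. The delay before $\mathsf X$ must then be $d-(q-c-\tau)$, which is also the final value of $y$. The word is executable exactly when both delays are nonnegative.

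Our language is the concatenation of three phases.

**Phase 1: integrality.** Execute

$$(\mathsf{SS})^*\,\mathsf{S\,T\,S\,Z}\qquad\text{and then}\qquad \mathsf L\,(\mathsf{SS})^*\,\mathsf{T\,S\,Z}.$$

By (3), this is possible exactly when $q$ is a positive even integer and $q-p$ is a positive odd integer. So from now on $p$ is odd, $q$ is even, and $1\le p<q$. The phase ends with $c=0$.

**Phase 2: decoding the inputs.** For $1\le i\le n$ let

$$G_i=(\mathsf S\,\mathsf L^{iN})^*\ \mathsf S\,\mathsf L^{iN-1}\,\mathsf T\,\mathsf L .$$

The total durations of its words are exactly the positive multiples of $m_i$. For an integer $c\in[0,p]$, equation (3) and $q>p$ give

$$c\xrightarrow{G_i}c'\iff c'\in[0,p]\ \text{ and }\ c'\equiv c-q\pmod{m_i}. \tag{4}$$

For $0\le j\le k+1$, put $G_j^+=G_{2j+1}$ and $G_j^-=G_{2j+2}$. Execute $G_j^+G_j^-\mathsf Z$ for each $j$ in turn. By (4), this is possible exactly when there are integers $u_0,\dots,u_{k+1}\in[0,p]$ such that

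$$q\equiv-u_j\pmod{m_{2j+1}},\qquad q\equiv u_j\pmod{m_{2j+2}}. \tag{5}$$

For $c,c'\in[0,p]$ we have $|c'-(c\pm u_j)|\le2p$, which is less than every modulus. So (4) becomes

$$c\xrightarrow{G_j^\pm}c'\iff c'=c\pm u_j\ \text{ and }\ c'\in[0,p]. \tag{6}$$

Write $h=u_{k+1}$. End the phase with

$$\mathsf S\,G_0^-\,\mathsf Z\qquad\text{and then}\qquad \mathsf L\,G_{k+1}^-\,G_0^+\,G_{k+1}^-\,\mathsf Z .$$

By (6), these succeed exactly when $u_0=1$ and $p=2h-1$.

**Phase 3: simulation.** Represent a register value $z\in[-h,h-1]$ by $c=z+h\in[0,p]$. Start with $G_{k+1}^+$, which sets $z=0$. Then follow the control graph of $\mathcal P$ to an accepting instruction, using these replacements:

| action of $\mathcal P$ | language |
|---|---|
| $z:=z\pm1$ | $G_0^\pm$ |
| $z:=z\pm u_j$ | $G_j^\pm$ |
| branch $z\ge0$ | $G_{k+1}^-G_{k+1}^+$ |
| branch $z<0$ | $G_{k+1}^+G_{k+1}^-$ |

The last two languages leave $c$ unchanged. The first is executable exactly when $c\ge h$, and the second exactly when $c+h\le 2h-1$. So the simulation is faithful, and it blocks if $z$ would leave $[-h,h-1]$.

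**Correctness.** If some real pair $(p,q)$ is good, then $\mathcal P$ accepts the input $(u_1,\dots,u_k)$ decoded in Phase 2.

Conversely, suppose $\mathcal P$ accepts $(u_1,\dots,u_k)$. Choose $h$ larger than these inputs and all values of $|z|$ in the run. Put $p=2h-1$, $u_0=1$ and $u_{k+1}=h$. The $m_i$ are odd and pairwise coprime, so there is an even $q>p$ satisfying (5). The integer pair $(p,q)$ is good, and all delays in the resulting run are integers.

This proves $\Sigma^0_1$-hardness in all four settings. For membership in $\Sigma^0_1$, note that a fixed sequence of edges imposes rational linear inequalities on the parameters and delays. If these have a real solution, they have a rational one, so witnesses can be enumerated. ∎

### 4.3 Three consequences of the construction

**One parametric clock.** *Over the rationals or reals in $[0,1]$, parametric reachability is undecidable with one parametric clock, one other clock, and two parameters.*

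Replace the constants $1,p,q$ in the guards by $s,p',1$, where $s,p'$ are the new parameters. Phase 1 forces $s>0$. After rescaling time, runs are exactly the original runs with $(p,q)=(p'/s,1/s)$. Since $1\le p<q$, good values of $s,p'$ lie in $[0,1]$. This improves the four clocks of [18] to two.

**Parameter synthesis.** *Every recursively enumerable subset of $\mathbb N^d$ is a projection of the set of good valuations of a two-clock PTA with $d+2$ parameters.*

Take $\mathcal P$ from Theorem B and add parameters $a_1,\dots,a_d$. After Phase 2, for each $1\le j\le d$, execute $G_j^+$, test $x=0\wedge y=a_j$, and execute $G_j^-$.

**Timed pushdown automata.** *With two parameters in constraints, nonemptiness is undecidable for the timed pushdown automata of [8] with one control clock, one stack clock, and stack height one.*

Keep $y$ on the stack. Every edge that tests $y$ also resets it, so it is a pop followed at once by a push with $y=0$.

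## 5. One parameter: proof of Theorem C

Fix a dense-time PTA with two clocks and one parameter $p$. As noted at the end of Section 4.2, if there is a good real value then there is a good rational one. The value $p=0$ gives an ordinary timed automaton, whose reachability problem is decidable. It remains to describe the good values $p=m/n$, with $m,n$ coprime positive integers.

Each such pair is obtained from $(1,1)$ by a unique sequence of the moves

$$\mathsf U:(m,n)\mapsto(m+n,n),\qquad \mathsf D:(m,n)\mapsto(m,m+n).$$

Call this sequence the **address** of $m/n$. It is the run of the subtractive Euclidean algorithm, read backwards.

We show that the addresses of good values form an effectively regular language. The addresses of positive integers are exactly the words of $\mathsf U^*$, so Theorem C will follow.

### 5.1 One real counter

A *counter system* has finitely many states, one real counter, and finitely many rules between states. It comes with a finite set $E$ of terms $ip+j$, where $i,j\in\mathbb Z$, and $0\in E$. A rule relates the old counter value $c$ to the new value $c'$ by a conjunction of constraints

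$$c\bowtie e,\qquad c'\bowtie e,\qquad c'-c\bowtie e,\qquad 0\bowtie e\qquad(e\in E).$$

We require every rule to bound $c$ and $c'$ from above and below.

**Lemma 6.** *One can compute a counter system, with states $s_0,s_1$, such that $p$ is good if and only if $(s_1,0)$ is reachable from $(s_0,0)$.*

*Proof.* We may assume that the target is entered by an edge resetting both clocks. Initially, and just after any reset, one clock is $0$. Record the location and the identity of that clock in the state. Record the value $c$ of the other clock in the counter.

Cut runs into segments in which the last edge, and only that edge, resets a clock. Within a segment, a cycle of non-resetting edges can be replaced by a delay. So finitely many edge sequences suffice as segments.

Fix such a sequence, with its edges taken at times $0\le t_1\le\dots\le t_r$. The clocks were last reset at times $-c$ and $0$. Every constraint compares a difference of two of these times with a term $ip+j$. Fourier–Motzkin elimination preserves this form. Eliminating $t_1,\dots,t_{r-1}$ leaves constraints on $c$, on $t_r$, on $t_r+c$, and on $p$ alone.

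The new counter value $c'$ is $t_r+c$, $t_r$ or $0$. In the last case, eliminate $t_r$ too. We obtain a rule with constraints of the permitted forms, except that when $c'=t_r$ it constrains $c'+c$ instead of $c'-c$.

Let $C$ be an upper bound on the constants of the PTA. Guards cannot distinguish clock values above $p+C$. Split each rule into two. In the first, add the constraint $c'\le p+C$. In the second, add $c'>p+C$, eliminate $c'$, and then set $c'=p+C+1$. The counter now stays in $[0,p+C+1]$, and we add these bounds to all rules.

Finally, make two copies of every state, in which the counter holds $c$ and $-c$ respectively. Rules that constrain $c'+c$ switch copies, which turns the sum into a difference. Merge the states of the target location into one state $s_1$. ∎

### 5.2 Boundedly many inexact steps

For $p=m/n$, multiply all counter values by $n$. The terms of $E$ become fixed integer forms $im+jn$.

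A **corner** is a triple $(s,z,\sigma)$, where $s$ is a state, $z\in\mathbb Z$ and $\sigma\in\{-1,0,1\}$. There is an **arc** from $(s,z,\sigma)$ to $(s',z',\sigma')$ if there are a rule from $s$ to $s'$ and reals $d,d'$ of signs $\sigma,\sigma'$ such that

$$(z+\varepsilon d,\ z'+\varepsilon d')$$

satisfies the rule for all sufficiently small $\varepsilon>0$. Whether an arc exists depends only, and computably, on $s,s',\sigma,\sigma'$ and the signs of

$$e,\qquad z-e,\qquad z'-e,\qquad z'-z-e\qquad(e\in E). \tag{7}$$

An arc is **exact** if $z'-z$ is the value of a term in $E$. A corner is an **anchor** if $z$ is the value of a term in $E$.

**Lemma 7.** *The following are equivalent.*

1. *The counter system has a run from $(s_0,0)$ to $(s_1,0)$.*
2. *There is a path of arcs from $(s_0,0,0)$ to $(s_1,0,0)$.*
3. *There is such a path with an anchor between any two inexact arcs.*

*Proof.* Clearly 3 implies 2.

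*2 implies 1.* A *region* is an integer singleton or an open interval between consecutive integers. Suppose $(c,c')$ satisfies a rule, and $\tilde c$ lies in the region of $c$. Choose an increasing bijection $\theta$ of $\mathbb R$ with

$$\theta(0)=0,\qquad \theta(t+1)=\theta(t)+1,\qquad \theta(c)=\tilde c.$$

All bounds are integers, so $(\tilde c,\theta(c'))$ satisfies the same rule. Moreover, $\theta(c')$ lies in the region of $c'$.

Associate with $(s,z,\sigma)$ the region of $z+\sigma/2$. Each arc gives a step between the associated regions. By the previous paragraph, these steps can be chained into a run.

*1 implies 3.* Fix a run with counter values $\mathbf c=(c_0,\dots,c_r)$, and fix its rules. Make all their inequalities non-strict, and keep the conditions $c_0=c_r=0$. This defines a nonempty compact polytope. Let $\mathbf z=(z_0,\dots,z_r)$ be an extreme point.

Cut the indices into blocks, separating $i$ from $i+1$ whenever $z_{i+1}-z_i\notin E$. We claim that every block contains an index with $z_i\in E$. Otherwise, every constraint on a single coordinate of the block, or linking the block to a neighbour, holds with slack. The whole block could then be shifted slightly in either direction, contradicting extremality. It follows that all $z_i$ are integers.

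For $0<\varepsilon\le1$, the point $\mathbf z+\varepsilon(\mathbf c-\mathbf z)$ satisfies the original constraints, including the strict ones. So the corners with values $z_i$ and signs $\operatorname{sgn}(c_i-z_i)$ form a path as in 3. ∎

For anchors $\alpha,\beta$, let $\Phi_{\alpha\beta}$ be the statement:

> There are corners $\kappa,\kappa'$ such that a path of exact arcs leads from $\alpha$ to $\kappa$; either $\kappa=\kappa'$ or there is an arc from $\kappa$ to $\kappa'$; and a path of exact arcs leads from $\kappa'$ to $\beta$.

Paths may be empty. Anchors are named by the finitely many triples $(s,e,\sigma)$ with $e\in E$, independently of $m,n$. By Lemma 7, $m/n$ is good exactly when the final anchor is reachable from the initial one in the finite graph with edge relation $\Phi$. Thus **goodness is a computable Boolean combination of the statements $\Phi_{\alpha\beta}$**.

### 5.3 Rotations as words

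Define the Christoffel word $w_{m,n}$ of length $m+n$ as follows. Position $i\in[0,m+n)$ has **value** $im\bmod(m+n)$. Its letter is $\mathsf A$ if the value is less than $n$, and $\mathsf B$ otherwise. Every value in $[0,m+n)$ occurs exactly once.

Write $<$ for the usual order on positions and $\prec$ for their order by value. Call a unary predicate on positions *regular* if a finite automaton decides it from the word with that position marked. Let $\mathcal L$ be first-order logic on the positions of $w_{m,n}$, with the two orders and all regular unary predicates. These predicates include the letters.

**Lemma 8.** *For each sentence of $\mathcal L$, the addresses of the pairs $(m,n)$ whose word satisfies it form an effectively regular language.*

*Proof.* A move transforms $w_{m,n}$ by replacing each position, of value $z$, with one or two consecutive children:

| move | parent letter | children's letters | children's values |
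|---|---|---|---|
| $\mathsf U$ | $\mathsf A$ | $\mathsf{AB}$ | $z,\ z+m+n$ |
| $\mathsf U$ | $\mathsf B$ | $\mathsf B$ | $z$ |
| $\mathsf D$ | $\mathsf A$ | $\mathsf A$ | $z$ |
| $\mathsf D$ | $\mathsf B$ | $\mathsf{AB}$ | $z,\ z+m$ |

To verify the table, follow the new rotation from $z$ until it returns to $[0,m+n)$. It returns at $z+m$ if $z<n$, and at $z-n$ otherwise. This is the value of the next parent.

For an address of length $r$, encode a position of the final word by bits $b_0b_1\dots b_r$. The bit $b_0$ selects its ancestor in $w_{1,1}=\mathsf{AB}$, and $b_i$ selects the child at step $i$. We let finite automata read the address and such codes in parallel.

- *Validity of a code* is checked by tracking the letter of the current ancestor.
- *The order $<$* is the lexicographic order on codes.
- *The order $\prec$* is the lexicographic order on reversed codes. Indeed, in each move every second child has value at least $m+n$, and every first child has a smaller value. Two children of the same kind are ordered as their parents are.
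- *A regular predicate* is recognised by a morphism $\eta$ from marked words to a finite monoid. Read the address and the code from right to left, guessing and checking the ancestors' letters. At level $i$, store the images under $\eta$ of three words: the final expansions of a level-$i$ letter $\mathsf A$ and of a level-$i$ letter $\mathsf B$, and the marked final expansion of the level-$i$ ancestor. The table determines the three images at level $i-1$ from those at level $i$. At level $0$ they give the image of the whole marked word.

So all atomic relations are recognised by finite automata. Regular languages are effectively closed under reversal, Boolean operations and projection. The lemma follows by induction on formulas. ∎

**Lemma 9.** *Each $\Phi_{\alpha\beta}$ is effectively expressible by a sentence of $\mathcal L$ that does not depend on $m,n$.*

*Proof.* Represent an integer $z$ by the position of value $z\bmod(m+n)$, together with the quotient $\lfloor z/(m+n)\rfloor$. The counter is bounded by a fixed linear form in $m,n$. So all quotients needed below lie in a fixed, computable finite range.

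Adding $m$ moves to the cyclically next position, and increments the quotient exactly when the current letter is $\mathsf B$. Adding $m+n$ only increments the quotient. Hence adding any fixed form $im+jn$ takes a fixed number of these operations and their inverses. The sign of $z$ is determined by its quotient and by whether its position is the first.

A nondeterministic two-way finite automaton on $w_{m,n}$ can therefore follow paths of exact arcs. It first computes and stores the signs of all $e$ and $e'-e$, for $e,e'\in E$. At each step it guesses the increment $e'\in E$ and determines the remaining signs in (7) by adding and subtracting fixed forms. It can also move to a given anchor, or test whether it is at one.

Two-way finite automata recognise only regular languages, effectively. So once the state, sign and quotient of $\kappa$ are fixed, "a path of exact arcs leads from $\alpha$ to $\kappa$" is a regular predicate on the position of $\kappa$. The same holds for paths from $\kappa'$ to $\beta$.

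It remains to express the single arc from $\kappa$ to $\kappa'$, that is, the signs in (7). Adding a fixed form is first-order definable from $<$ and the letters. Two represented integers are compared first by their quotients and then by $\prec$. Finally, a quantifier over corners is a quantifier over positions together with a finite disjunction. ∎

By Lemmas 6, 7 and 9, goodness of $m/n$ is expressed by a computable sentence of $\mathcal L$. Lemma 8 now proves **Theorem C**. ∎

## 6. Proof of Corollary D

The one-clock case is decidable [1, 4, 18]. The case $(2,1)$ is decidable by Theorem C in dense time, and by [7] in discrete time. All cases with $c\ge2$ and $k\ge2$ are undecidable by Theorem A.

For $c\ge3$ and $k=1$, undecidability over $\mathbb N$ in both time models is due to [4]. It transfers to rational and real parameters by forcing integrality at the start: reset $x$ at $x=1$ any number of times, test $x=0\wedge y=p$, and reset all clocks. ∎

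The corollary counts all clocks. We make no claim about the finer case of one parameter, at most two parametric clocks, and additional non-parametric clocks in dense time. The complexity of the problem in Theorem C also remains to be determined.
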